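\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{defin}[prop]{Definition}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{theorem}[prop]{Theorem}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\eps}{\varepsilon}
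\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Der}{D}

\title{Existence of stability conditions on all complex tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every complexified K\"ahler class $B+i\omega$ on a compact complex torus $X$ gives a Bridgeland stability condition with central charge $-\int_Xe^{-B-i\omega}\ch$ and with the full support property. The torus may have any dimension and need not be algebraic.
\end{abstract}

\maketitle

\section{Introduction}

Stability conditions on triangulated categories go back to T. Bridgeland \cite{Br1}. For a compact K\"ahler manifold $X$ let $\Der^b(X)$ be the bounded derived category of $\cO_X$-modules with coherent cohomology. Mirror symmetry predicts stability conditions on $\Der^b(X)$ attached to complexified K\"ahler classes $B+i\omega$. For a torus the expected central charge is
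\[ Z_{B,\omega}(E)=-\int_X e^{-B-i\omega}\ch(E); \]
see \cite{BMT} and \cite{Po2} for the algebraic case.

Such stability conditions were constructed on abelian surfaces by Bridgeland \cite{Br2}, and on abelian threefolds by A. Maciocia and D. Piyaratne \cite{MP} and by A. Bayer, E. Macr\`i and P. Stellari \cite{BMS}. Products of elliptic curves were treated by Y. Liu \cite{Liu} and in \cite{LMPSZ}. Recently C. Li \cite{Li} proved that every projective manifold has a stability condition. This was extended to projective families in \cite{LLL}, and Y. Cheng \cite{Ch} established the full numerical support property. These general results rest on an embedding into projective space. On the non-algebraic side, existence is known for tori without Hodge classes of intermediate degree (\cite{HMS}, \cite{Me}). Our main result covers all tori.

\begin{theorem}\label{main}
Let $X$ be a compact complex torus, $B\in H^{1,1}(X,\RR)$, and $\omega$ a K\"ahler class. Then there is a stability condition on $\Der^b(X)$ with central charge $Z_{B,\omega}$. It has the full support property: for any norm on $H^*(X,\RR)$ there is a constant $c$ such that
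\[ \|\ch(E)\|\le c\,|Z_{B,\omega}(E)|\qquad\text{for all semistable }E. \]
\end{theorem}

The proof compares $X$ with a product $A$ of elliptic curves having the same universal cover. In general there is no nonconstant map between $X$ and $A$. But if we allow coefficients in finite von Neumann algebras, there is a functor $\Phi$ from complexes on $X$ to complexes on $A$ which preserves the Chern character as a constant form. In Sections 2 and 3 we construct stability conditions on $A$ with such coefficients. In Section 4 we approximate the truncations of $\Phi E$ by complexes on $X$. In Section 5 we remove the coefficients and show that these truncations come from $\Der^b(X)$. The method needs the flat structure, and we make no claim about other K\"ahler manifolds.

Line bundles with real Chern class appear in this way in the work of M. Gromov \cite{Gr}; see \cite{Ey} for the $L^2$-cohomology of coherent sheaves. The functor $\Phi$ uses the algebra of a measured foliation in the sense of A. Connes \cite{Co}. Section 2 adapts Bridgeland's deformation argument, A. Polishchuk's inducing of t-structures \cite{Po1} and a uniqueness lemma from \cite{FLZ}. The double cover of $\PP^1$ and the isogenies in Section 3 also occur in \cite{Li}, where the double cover is used in the opposite direction.

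\section{Stability conditions with von Neumann coefficients}

In this section we set up stability conditions on categories with real-valued dimensions, and show how to deform and to induce them.

An \emph{algebra} is a von Neumann algebra with separable predual and a faithful normal tracial state $\tr$. Embeddings preserve the trace, and tensor products of algebras are von Neumann tensor products. We use the following facts about the ring $\cU(M)$ of operators affiliated with $M$ (see \cite[Ch.~6, 8]{Lu}). It is an Ore localization of $M$, von Neumann regular and self-injective. Its modules have an additive dimension, which is compatible with extension of scalars and with directed unions. Modules of dimension zero are called \emph{null}. Over a $\mathrm{II}_1$ factor, finitely generated projective modules are classified by their dimension. Moreover, the double dual is exact, kills null modules, and turns a module of finite dimension into a finitely generated projective one of the same dimension. We call the double dual of a colimit the \emph{completed colimit}.

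We fix a nonseparable $\mathrm{II}_1$ factor $\bM$ into which every algebra embeds, any two embeddings being unitarily conjugate. It is obtained from a chain of length $\omega_1$ of free products and HNN extensions \cite{Ue}. Every extension of an algebra $M\subset\bM$ embeds into $\bM$ over $M$. Using amalgamated free products one sees that $M$ is its own double commutant in $\bM$.

For a projective manifold $Y$ let $\cD(Y)$ be the category of perfect complexes of $\cO_Y\otimes\cU(\bM)$-modules. Every countable diagram in $\cD(Y)$ is defined over some algebra. Conversely, a diagram over any algebra determines one in $\cD(Y)$ up to isomorphism. We fix a generator $P$ of $\Der^b(Y)$ and put $\|G\|=\sum_i\dim\Hom(P,G[i])$. Since $Y$ is smooth and proper, $\cD(Y)$ consists of the dg modules over $R\Hom(P,P)\otimes\cU(\bM)$ which are perfect over $\cU(\bM)$.

A sequence $G_1\to G_2\to\dots$ in a bounded range of degrees is \emph{Cauchy} if the sizes $\|\cdot\|$ of its cones are summable. Its completed colimit $G_\infty$ lies in $\cD(Y)$, and $\|\cone(G_j\to G_\infty)\|\to0$. By duality, Cauchy sequences $G_1\leftarrow G_2\leftarrow\dots$ have limits as well.

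A \emph{slicing} is a family of bounded t-structures $(\cP(>\phi),\cP(\le\phi))$, $\phi\in\RR$, with $\cP(>\phi)$ decreasing and $\cP(>\phi+1)=\cP(>\phi)[1]$. We put $\cP(\ge\phi)=\bigcap_{\psi<\phi}\cP(>\psi)$ and define $\cP(I)$ for an interval $I$ by intersection. Truncations are written $G_{>\phi}$, $G_{\le\phi}$ and $G_{(a,b]}$. A \emph{charge} is a complex linear combination of functions $\chi(V\otimes-)$ with $V\in\Der^b(Y)$.

\begin{defin}
A measured stability condition on $Y$ consists of a charge $Z$ and a slicing $\cP$ of $\cD(Y)$ such that, for some constant $c$, every $0\ne G\in\cP((a,b])$ with $b-a\le1/2$ satisfies $Z(G)\in\RR_{>0}e^{i\pi(a,b]}$ and $\|G\|\le c|Z(G)|$.
\end{defin}

Finite Harder--Narasimhan filtrations are not required. The definition implies $\cP(\le\phi)=\bigcap_{\psi>\phi}\cP(\le\psi)$.

\begin{lemma}\label{basic}
Let $(Z,\cP)$ be a measured stability condition.
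\begin{enumerate}
\item[(a)] The function $s_\phi(G)=\Ima e^{-i\pi\phi}Z(G_{(\phi,\phi+1]})\ge0$ is subadditive in triangles and bounded by a multiple of $\|G\|$. The categories $\cP(\le\phi)$ and $\cP(\ge\phi)$ are closed under limits of Cauchy sequences.
\item[(b)] If $(Z,\cP')$ is another one, with $\cP(>\phi)\subset\cP'(\ge\phi-1)$ and $\cP'(>\phi)\subset\cP(\ge\phi-1)$ for all $\phi$, then $\cP=\cP'$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Subadditivity follows from the long exact cohomology sequence. By a resolution of the diagonal, $G$ is a summand of an extension of finitely many objects $V_j\otimes R\Hom(V_j',G)$, with fixed $V_j,V_j'\in\Der^b(Y)$. This gives the bound, because $s_\phi(V\otimes N)$ is additive in $N$ and hence proportional to $\dim N$. Finally, $\cP(\le\phi)$ is defined by $s_\psi=0$ for $\psi\ge\phi$, and $\cP(\ge\phi)$ by $s_\psi=0$ for $\psi\le\phi-1$.

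(b) By orthogonality $\cP(\le\phi)\subset\cP'(\le\phi+1)$, and conversely. Let $G\in\cP(\le\phi)$, and let $G'\to G\to G''$ be its $\cP'$-truncation at some $\psi>\phi$. Then $G'$ lies in $\cP'((\psi,\phi+1])$ and in $\cP([\psi-1,\psi])$. Looking at $Z(G')$ we get $G'=0$. So $\cP(\le\phi)\subset\cP'(\le\phi)$, and we conclude by symmetry.
\end{proof}

\begin{prop}\label{deform}
Let $q:Y\to Y'$ be finite, possibly the identity, let $(Z',\cP')$ be a measured stability condition on $Y'$, and let $0<\eps\le1/100$. Let $\cP$ be a slicing on $Y$ with $q_*\cP((a,b])\subset\cP'([a-\eps,b])$ for all $a<b$. Let $Z$ be a charge with
\[ |Z(G)-Z'(q_*G)|\le\eps|Z'(q_*G)| \]
whenever $q_*G\in\cP'(I)$ with $|I|\le1/2$. Then there is a measured stability condition $(Z,\cQ)$ with $\cP(>\phi+3\eps)\subset\cQ(>\phi)\subset\cP(>\phi-3\eps)$.
\end{prop}
\begin{proof}
The sizes of $G$ and $q_*G$ are comparable. Applying $q_*$ to truncation triangles shows that $q_*G\in\cP'([a,b])$ implies $G\in\cP([a,b+\eps])$. If $0\neq G\in\cP((a,b])$ and $b-a\le1/4$, then $Z(G)$ has phase in $(a-2\eps,b+\eps)$ and $\|G\|\le c|Z(G)|$.

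We construct the t-structure for $\phi=0$; the other ones are obtained by rotation. Put $\theta=\Ima Z$ and $\cA=\cP((-1/2,1/2])$. Let $\cT\subset\cA$ consist of the objects whose nonzero quotients have $\theta>0$, and $\cF$ of those whose subobjects have $\theta\le0$. These categories are orthogonal and closed under extensions. They contain $\cP((3\eps,1/2])$ and $\cP((-1/2,-3\eps])$ respectively. To see that they form a torsion pair, it therefore suffices to decompose the objects of
\[ \cK=\{G\mid q_*G\in\cP'([-4\eps,3\eps])\}\subset\cA. \]

Call $W\subset G\in\cK$ \emph{strict} if $W$ and $G/W$ lie in $\cK$. On $\cK$ the size is comparable with $\Rea Z$, and $\cK$ is closed under limits. Hence every chain of strict subobjects has an upper and a lower bound, which are limits of Cauchy sequences from the chain. For an arbitrary $W\subset G$ let $W^\sharp$ be the preimage of $(G/W_{>-3\eps})_{>3\eps}$. It is strict, $\theta(W^\sharp)\ge\theta(W)$, and $W^\sharp=G$ only if $G/W\in\cP(>3\eps)$.

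Let $0\ne B\in\cK$ with $\theta(B)\le0$. Write $W\prec W'$ for strict subobjects with $W\subset W'$ and $\theta(W)<\theta(W')$. By Zorn's lemma there is a maximal $W\succeq0$. Then $B/W$ is nonzero, and it lies in $\cF$ by the $\sharp$-construction.

Now let $G\in\cK$ and consider the strict $W$ with $G/W\in\cF$. This condition passes to the limit $W_\infty$ of a decreasing sequence, because any $U\subset G/W_\infty$ satisfies
\[ \theta(U)\le\theta(U\cap W_j/W_\infty)\le\Rea Z(W_j/W_\infty)\longrightarrow0. \]
Choose a minimal such $W$. If $W\notin\cT$, then $W$ has a nonzero strict quotient with $\theta\le0$, hence one in $\cF$. This contradicts minimality.

Let $(\cQ(>\phi),\cQ(\le\phi))$ be the tilted t-structures, and put $\theta_\phi=\Ima e^{-i\pi\phi}Z$. To prove monotonicity, let $\psi<\phi\le\psi+\eps$ and take a nonzero map $G\to G'$ from $\cQ(>\phi)$ to $\cQ(\le\psi)$. It induces a nonzero map on $H^0$ in $\cP((\phi-1/2,\phi+1/2])$. The image $I$ lies in $\cP((\phi-3\eps,\psi+3\eps])$ and has $\theta_\phi(I)>0$. The cone $J$ of $I\to G'$ lies in $\cP(\le\phi+1/2)$. The fibre $I'$ of $G'\to J_{\le\psi+1/2}$ is an extension of $J_{>\psi+1/2}$ by $I$, and a subobject of $H^0(G')$ in the heart centred at $\psi$. So $\theta_\psi(I)\le\theta_\psi(I')\le0$, which is impossible. Finally, nonzero objects of $\cQ((\psi,\phi])$ have $\theta_\psi>0\ge\theta_\phi$, and longer intervals are handled by subdivision.
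\end{proof}

We will use the following consequence of the long exact sequence. Let $T\to G\to G'$ be a triangle with $T\in\cP(>a)$, and let $a<b\le a+1/2$. Then $G_{\le a}=G'_{\le a}$, and in $\cP((a,a+1])$
\begin{equation}\label{quot}
G_{(a,b]}\to G'_{(a,b]}\ \text{ is an epimorphism with kernel in }\cP((a,b]).
\end{equation}

Let $F$ be an exact functor from a triangulated category to $\cD(Y)$, and let $\eps<1/8$. A \emph{$(\phi,\eps)$-cover} of $Q$ is a morphism $T\to Q$ such that $FT\in\cP(>\phi-\eps)$ and the map $(FQ)_{>\phi}\to F\cone(T\to Q)$ factors through an object of $\cP(>\phi+1/2)$.

\begin{lemma}\label{cover}
Suppose every object has a $(\psi,\eps)$-cover for all $\psi\ge\phi$. Let $\delta,k>0$. Starting from any $Q$ and passing finitely often to the cone of such a cover, we reach an object $Q'$ with $\|(FQ')_{(\phi,\phi+k]}\|\le\delta$.
\end{lemma}
\begin{proof}
Let $Q_1$ be the cone of a $(\phi,\eps)$-cover of $Q$. By \eqref{quot} and the definition, $(FQ_1)_{(\phi-\eps,\phi+1/4]}$ is a quotient of $(FQ)_{(\phi-\eps,\phi]}$ with kernel in $\cP((\phi-\eps,\phi])$. If we iterate, the numbers $\Rea e^{-i\pi\phi}Z((FQ_j)_{(\phi,\phi+1/4]})$ therefore have a finite sum. So the size of this piece tends to zero. Now continue with $\phi+1/4$, $\phi+1/2$ and so on. By \eqref{quot}, later steps do not increase the numbers belonging to earlier intervals.
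\end{proof}

\begin{prop}\label{induce}
Let $q:Y\to Y'$ be finite and flat, with $q_*q^*\cP'(>\phi)\subset\cP'(>\phi-\eps)$ for all $\phi$. Then $Y$ has a slicing $\cP$ as required in Proposition \ref{deform}.
\end{prop}
\begin{proof}
Put $\cP(\le\phi)=q_*^{-1}\cP'(\le\phi)$, and let $\cP(>\phi)$ be its left orthogonal. The map $q^*((q_*Q)_{>\psi})\to Q$ is a $(\psi,\eps)$-cover. Lemma \ref{cover} gives $G\to Q_1\to Q_2\to\dots$ with $\|(q_*Q_j)_{(\phi,\phi+j]}\|\to0$. By \eqref{quot} the sequence $(q_*Q_j)_{\le\phi}$ is Cauchy. The parts of phase $>\phi+j$ eventually have no cohomology in any fixed degree, by Serre duality. Hence the completed colimit $Q_\infty$ lies in $\cD(Y)$, and $q_*Q_\infty=\lim(q_*Q_j)_{\le\phi}\in\cP'(\le\phi)$.

The fibre of $G\to Q_\infty$ is a completed colimit of extensions of objects in $q^*\cP'(>\phi)$, so it lies in $\cP(>\phi)$. Its direct image lies in $\cP'(\ge\phi-\eps)$ by \eqref{quot} and Lemma \ref{basic}(a).
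\end{proof}

\section{Some stability conditions on products of elliptic curves}

In this section we construct measured stability conditions on $C^n$, where $C=\CC/\ZZ[i]$, one factor at a time.

For a sheaf $V$ on $\PP^1$ or $C$ put $z_\tau(V)=\tau\rk V-\deg V$. If $\tau$ lies in the upper half plane $\HH$, let $\psi(V)\in(0,1]$ be the phase of $z_\tau(V)$. Fix a measured stability condition $(Z,\cP_Y)$ on $Y$. Let $Z_\tau$ be the product charge, with $Z_\tau(F\boxtimes V)=Z(F)z_\tau(V)$, and let $p$ be the projection to $Y$. A slicing $\cP$ on the product \emph{fits} $V$ if $\cP_Y(I)\boxtimes V\subset\cP(I+\psi(V))$ for all intervals $I$.

\begin{prop}\label{line}
For every $\tau\in\HH$ there is a unique measured stability condition $(Z_\tau,\cP)$ on $Y\times\PP^1$ which fits all $\cO(k)$. The functor $\otimes\,\cO(1)$ moves its phases by $O(1/\Ima\tau)$.
\end{prop}
\begin{proof}
Put $\psi_k=\psi(\cO(k))$ and $A_k(G)=Rp_*G(-k)$. There are triangles $A_{k+2}\to A_{k+1}^{\oplus2}\to A_k$, and $G$ is an extension of $A_1(G)\boxtimes\cO(-1)[1]$ by $A_0(G)\boxtimes\cO$. Suppose $\cP$ fits $\cO(k-1)$ and $\cO(k)$. Adjunction, duality and these triangles give
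\begin{equation}\label{window}
\begin{aligned}
A_j\,\cP(\le\phi)&\subset\cP_Y(\le\phi-\psi_{\min(j,k)})&&\text{for }j\ge k-1,\\
A_j\,\cP(>\phi)&\subset\cP_Y(>\phi-1-\psi_{\max(j-2,k-1)})&&\text{for }j\le k+2.
\end{aligned}
\end{equation}
For $k=0$ this shows that $A_0$ and $A_1$ increase the length of a phase interval by at most $\ell=1+\psi_{-1}-\psi_0<1$. It also shows that two slicings which fit $\cO(-1)$ and $\cO$ differ by at most $\ell$. So uniqueness follows from Lemma \ref{basic}(b).

\emph{Step 1. If $(Z_\tau,\cP)$ fits $\cO(k-1)$ and $\cO(k)$, it fits all line bundles.} Let $G'\to F\boxtimes\cO(k+1)\to G''$ be a truncation triangle. Then $A_{k+2}(G'')\cong A_{k+2}(G')[1]$, and this object is zero by \eqref{window}. So $\cP$ restricts to $\cD(Y)\boxtimes\cO(k+1)$. As $\cO(k+1)$ is an extension of $\cO(k-1)[1]$ by $\cO(k)^{\oplus2}$, the restriction differs from the expected slicing by at most $1$. They agree by Lemma \ref{basic}(b). For $\cO(k-2)$ use $A_{k-1}$.

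\emph{Step 2. Small deformations of $\tau$ still fit $\cO(-1)$ and $\cO$.} Apply Proposition \ref{deform} with $\eps$ small compared with $1-\ell$. To compute a new truncation $G'\to F\boxtimes\cO\to G''$ we may assume that $F$ has phases in an interval of length $6\eps$. Then $A_1(G'')\cong A_1(G')[1]$ and $A_1(G')$ have phases in a common interval of length $<1$, so they vanish. Conclude as in Step 1. For $\cO(-1)$ use $A_0$.

\emph{Step 3. If $\tau\in\HH$ and $G\in\cP(I)$ with $|I|\le1/2$, then $|Z_{\tau'}(G)-Z_\tau(G)|\le3|\tau'-\tau|\,|Z_\tau(G)|/\Ima\tau$.} By subdivision it suffices to prove this with constant $2$ for sufficiently short intervals. Unless $Z_{\tau'}(G)$ is independent of $\tau'$, write $Z_{\tau'}(G)=v(\tau'-\tau_0)$. Then $Z(A_kG)=v(\tau_0-k+1)$. If the claim fails, there are objects in shrinking intervals with $|\tau_0-\tau|\le\Ima\tau/2$. Pass to a limit of $\tau_0$, of the phase $\nu$ of $v$, and of the intervals modulo $2$, which shrink to a point $\phi$. Let $\psi^0_k$ be the phase of $\tau_0-k$, and put
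\[ y_k=\nu-\phi+\psi^0_{k-1}+\psi_k,\qquad g_k=\psi_k-\psi_{k-2}>0. \]
By \eqref{window} we have $y_k\in[-1+g_k,0]+2\ZZ$ for all $k$. Since $0<y_k-y_{k-1}<1+g_k$, the sequence stays in one interval of length $1$. But its total increase is $2$, a contradiction.

\emph{Step 4.} For $\tau=-1/2$ put $\psi_0=1$ and $\psi_{-1}=0$. Let $\cP(I)$ consist of the $G$ with $A_0(G),A_1(G)\in\cP_Y(I-1)$. This is the termwise slicing on representations of the Kronecker quiver in $\cD(Y)$. It is a measured stability condition for $Z_\tau=-\frac12(Z\circ A_0+Z\circ A_1)$, and it fits $\cO(-1)$ and $\cO$. By Step 2 we can deform it into $\HH$. By Steps 2 and 3 we can continue along any path in $\HH$, with steps whose size is locally bounded below. The slicing moves by at most a constant times the hyperbolic length of the path. By uniqueness, $\otimes\,\cO(1)$ replaces $\tau$ by $\tau+1$, which gives the last assertion.
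\end{proof}

Let $Y$ be a product of elliptic curves, and let $g$ be a random variable on a probability space $\Omega$ with values in $Y\times\hat Y$. Translating and twisting by $g$ turns an object $G$ over $M$ into an object $gG$ over $M\otimes L^\infty(\Omega)$. We call $g$ \emph{generic} if its distribution is the Haar measure.

\begin{lemma}\label{twist}
For every measured stability condition on $Y$, the functor $g$ preserves $\cP(\le\phi)$ and $\cP(\ge\phi)$.
\end{lemma}
\begin{proof}
First let $g$ be Haar distributed on one of the elliptic factors of $Y\times\hat Y$. On this curve let $D$ be the divisor given by $m$ independent copies of $g$. Both $\cO_D$ and $\cO_{m\cdot0}$ are quotients of $\cO(m\cdot0)$ by line bundles of degree zero, whose size is bounded independently of $m$. Convolving $G$ with $\cO_D$ gives $m$ copies of $gG$. Convolving it with $\cO_{m\cdot0}$ gives an extension of $m$ copies of $G$. By Lemma \ref{basic}(a) we get $m\,s_\phi(gG)\le m\,s_\phi(G)+O(1)$. This proves the assertion for $g$. As $g$ preserves $Z$, it follows that $s_\phi(gG)=s_\phi(G)$.

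By composition the same holds for a generic $h$. If $g$ is arbitrary and $h$ is generic and independent of $g$, then $hg$ is generic. Hence $s_\phi(gG)=s_\phi(hgG)=s_\phi(G)$.
\end{proof}

Consequently we can transport a measured stability condition along an isogeny $f$, by putting $\cP'(I)=f_*^{-1}\cP(I)$. Indeed, $f_*f^*$ is a sum of constant twists, so $f^*\cP(I)\subset\cP'(I)$. Orthogonality and the existence of truncations follow because $G$ is a summand of $f^*f_*G$.

Call a measured stability condition $(Z_\tau,\cP)$ on $Y\times C$ \emph{admissible} if it fits all stable sheaves whose phase lies in some fixed arc of length $4/5$ in $\RR/\ZZ$.

\begin{lemma}\label{adm}
\begin{enumerate}
\item[(a)] For each $\tau$ there is at most one admissible $(Z_\tau,\cP)$.
\item[(b)] If $(Z_\tau,\cP)$ fits all stable sheaves up to an error $\delta\le1/50$ in the phases, it is admissible.
\end{enumerate}
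\end{lemma}
\begin{proof}
Put $R_V(G)=Rp_*(G\otimes V^\vee)$. If $\cP$ fits $V$ up to $\delta$, then adjunction and duality give
\[ R_V\cP((a,b])\subset\cP_Y((a-1-\psi(V)-\delta,\ b-\psi(V)+\delta]). \]

(a) The two arcs overlap. After an autoequivalence of $C$, both slicings fit all line bundles of large degree. Let $L$ have degree one. The sheaf $\cO_\Delta$ is a summand of a finite extension of objects $L^{m-b}\boxtimes L^{-m-b}[j]$, with $j\ge0$ and with $b$ bounded independently of $m$. So $G$ is a summand of an extension of objects $R_{L^{m+b}}(G)\boxtimes L^{m-b}[j]$. Letting $m\to\infty$ we obtain the hypothesis of Lemma \ref{basic}(b).

(b) Let $V$ be stable of rank $r$ and phase $\psi\in[1/10,9/10]$. Choose a stable $V'\not\cong V$ of the same class and a point $y\in C$. Let $G'\to F\boxtimes V\to G''$ be the truncation at $\chi$. Since $R_{V'}(F\boxtimes V)=0$, the object $W=R_{V'}(G'')\cong R_{V'}(G')[1]$ has phases within $\delta$ of $\chi-\psi$. We have
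\[ rZ_\tau(G')=z_\tau(V)Z(G'|_y)+Z(W),\qquad rZ_\tau(G'')=z_\tau(V)Z(G''|_y)-Z(W). \]
If $F\in\cP_Y(\le\chi-\psi)$, the restricted triangle shows that $G'|_y\in\cP_Y((\chi-1-\delta,\chi-\psi])$. Then both terms of $rZ_\tau(G')$ lie in the half plane with phases $[\chi-1,\chi]$. Since $G'\in\cP((\chi,\chi+\delta])$, we get $G'=0$. If $F\in\cP_Y(>\chi-\psi)$, then $G''|_y\in\cP_Y((\chi-\psi,\chi+\delta])$. Both terms of $rZ_\tau(G'')$ are then zero or have phase in $(\chi,\chi+1)$. Since $G''\in\cP((\chi-\delta,\chi])$, we get $G''=0$.
\end{proof}

\begin{theorem}\label{product}
For $\tau\in\HH^n$ there is a measured stability condition $\sigma_\tau$ on $C^n$ with charge $z_{\tau_1}\otimes\dots\otimes z_{\tau_n}$. Its slicing depends continuously on $\tau$. Autoequivalences of a factor, and direct and inverse images under isogenies of a factor, change its parameter and shift its phases just as they do on $C$.
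\end{theorem}
\begin{proof}
We use induction, starting from a point with $Z=\chi$ and with modules in phase $0$. Let $Y=C^{n-1}$. Let $q:C\to\PP^1$ be the double cover, so that $q_*\cO=\cO\oplus\cO(-2)$ and $z_\tau\circ q_*=z_{2\tau+2}$. For $\Ima\tau_n\gg0$, Propositions \ref{line}, \ref{induce} and \ref{deform} give a measured stability condition on $Y\times C$ with the product charge.

If $V$ is stable of slope $\mu$, the slopes of $q_*V$ lie in $[\mu/2-2,\mu/2]$. A skyscraper sheaf on $\PP^1$ is a summand of the cone of a map $\cO(-k)\to\cO(k)$ for every $k>0$. So Lemma \ref{adm}(b) applies, and the result is admissible.

Autoequivalences and isogenies preserve admissibility. Isogenies therefore give existence for all $\tau_n$, and Lemma \ref{adm}(a) gives the last assertion. It also shows that $\sigma_\tau$ fits every stable sheaf, because these symmetries allow us to centre the excluded arc at any rational slope. Finally, let $\tau'$ be close to $\tau$. By induction and Lemma \ref{adm}, the small deformation of $\sigma_\tau$ with the charge of $\sigma_{\tau'}$ is $\sigma_{\tau'}$.
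\end{proof}

Let $\eta$ be the flat form of the product principal polarization on $C^n$, and let $d$ be the difference map. For rational $\kappa,\kappa'$ put
\[ \gamma(\kappa,\kappa')=\kappa\,d^*\eta-\kappa'(p_1^*\eta+p_2^*\eta). \]

\begin{cor}\label{gauss}
Fix $\tau$ and $\eps>0$. If $\kappa$ is large and $\kappa'$ is small, there is a projectively flat bundle on $C^n\times C^n$ with $c_1/\rk=\gamma(\kappa,\kappa')$ whose integral functor moves the phases of $\sigma_\tau$ by less than $\eps$.
\end{cor}
\begin{proof}
Choose $m$ with $m^2\kappa,m^2\kappa'\in\ZZ$, and take the direct image under $[m]\times[m]$ of a line bundle of class $m^2\gamma$. Its functor is a composition of isogenies, twists and the Fourier--Mukai transform. On each factor it acts on slopes by $\mu\mapsto\kappa-\kappa'-\kappa^2/(\mu+\kappa-\kappa')$, which tends to the identity. The shift of phases tends to zero, since a point goes to a bundle of slope $\kappa-\kappa'$. Now use continuity.
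\end{proof}

\section{Complexes on tori}

In this section we compare $X=\CC^n/\Lambda$ with $A=C^n=\CC^n/\Lambda'$. We diagonalize $B$ and $\omega$ simultaneously, so that $B+i\omega=\sum\tau_j\,dx_j\wedge dy_j$ with $\tau\in\HH^n$. We rescale the coordinates so that all nonzero values of $\eta=\sum dx_j\wedge dy_j$ on $\Lambda\times\Lambda$ are irrational. From now on $\cP$ is the slicing of $\sigma_\tau$.

A \emph{complex over $M$} on a torus $T$ is a bounded graded smooth bundle of finitely generated projective $M$-modules with a flat $\bar\partial$-superconnection. Let $\Perf(T;M)$ be the idempotent completion of the dg category of such complexes. For $M=\CC$ it is $\Der^b(T)$ (\cite{Bl}, \cite{BSW}). Direct images under projections are perfect by elliptic theory over $C^*$-algebras \cite{MF}. Tensor products of complexes are taken over the tensor product of their algebras. Isomorphisms are understood after an extension of scalars. Outside Lemma \ref{vanish} and the Hilbert space arguments of Section 5, cohomology is tensored with $\cU(M)$. It then agrees with reduced $L^2$-cohomology tensored with $\cU(M)$.

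A constant real $(1,1)$-form $\gamma$ is the curvature of a Hermitian line bundle $L_\gamma$ on the universal cover of $T$. The lattice acts on its sections by a projective unitary representation $U_\lambda$. Let $\cN_\gamma$ be the twisted group von Neumann algebra of the opposite cocycle, with generators $u_\lambda$. Then $L_\gamma\otimes\cN_\gamma$ descends to a line bundle $\LL_\gamma$ on $T$ over $\cN_\gamma$.

Consider a projectively flat unitary bundle with curvature $\gamma$ whose nontrivial lattice elements have monodromy of trace zero. Its monodromy defines an embedding of $\cN_\gamma$, so over $\bM$ it is a positive real multiple of $\LL_\gamma$. We call such bundles \emph{regular}. We abbreviate $L_{a\eta}$, $\cN_{a\eta}$, $\LL_{a\eta}$ to $L^a$, $\cN_a$, $\LL_a$. On $X$ the algebras $\cN_a$ with $0\neq a\in\ZZ$ are factors, by our choice of coordinates.

\begin{lemma}\label{vanish}
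Let $B$ be a complex over an algebra, or a complex of Hilbert bundles, whose fibres are exact in positive degrees. For $a\gg0$ we have $H^i(T,B\otimes\LL_a)=0$ for all $i>0$. In the first case there is also a morphism $\LL_{-a}^{\oplus r}\to B$ which is surjective on $H^0$ of all fibres. The same holds for the powers of an ample line bundle.
\end{lemma}
\begin{proof}
Splitting off contractible summands, we may assume that $B$ lies in degrees $\le0$. On the universal cover, the Laplacian on $L^a$-valued $(0,q)$-forms with $q\ge1$ is a harmonic oscillator with positive lowest eigenvalue. By Mehler's formula and rescaling, $h=\bar\partial^*\Box^{-1}$ has a kernel whose $L^1$-norm in each variable is $O(a^{-1/2})$. So $h$ acts on bounded forms with values in any Banach space and commutes with the lattice.

Write $B$ as a smooth summand of a trivial bundle and compress $h$ to it. If $D$ is the superconnection, then $Dh+hD=1+O(a^{-1/2})$ in the supremum norm in positive total degree. The error term gains regularity. Hence the Neumann series solves $Du=f$ for closed $f$ of positive degree, with $u$ smooth and $\|u\|\le ca^{-1/2}\|f\|$.

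Given $b\in B^0_y$, multiply a local extension of $b$ by a cut-off Gaussian section of $L^a$ centred at $y$. The result $s$ has $\|Ds\|=O(1)$. So a closed section has value $b+O(a^{-1/2})$ at $y$. Surjectivity is an open condition and $T$ is compact.
\end{proof}

\begin{cor}\label{resol}
Let $B$ be a complex over an algebra as in Lemma \ref{vanish}. The cone of $\LL_{-a_0}^{\oplus r}\to B$ is a summand of a finite extension of objects $\LL_{-a_j}[j]$ with $j\ge1$. The $a_j$ can be taken arbitrarily large.
\end{cor}
\begin{proof}
Apply the lemma to the successive cones. There are no nonzero morphisms from a fixed complex to a complex in sufficiently negative degrees.
\end{proof}

In particular, $\Perf(A;M)$ is generated by the ordinary line bundles $L^a$. So it is the category of algebraic perfect complexes over $\cO_A\otimes M$, and it maps to $\cD(A)$. The localization theorem of Thomason and Neeman \cite{Ne} gives the following. If $G\in\Perf(A;M)$ and $S\to G$ is a morphism in $\cD(A)$, then its extension by zero $S\oplus S[1]\to G$ lifts to $\Perf(A;M')$ for some $M'\supset M$.

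Put $M_1=L^\infty(X)\rtimes\Lambda'$. For a complex $B$ on $X$ over $M$ and $z\in\CC^n$, take the bounded measurable sections of $x\mapsto B_{z+x}$ on $X$, and extend scalars from $L^\infty(X)$ to $M_1$. The superconnection acts in the variable $z$. Translation of $z$ by $\Lambda'$ is undone by the unitaries of $M_1$. We obtain a complex $\Phi B$ on $A$ over $M\otimes M_1$. Exchanging $X$ and $A$ gives a functor $\Psi$, with $M_2=L^\infty(A)\rtimes\Lambda$. Both can be applied to one factor of a product.

\begin{lemma}\label{phi}
\begin{enumerate}
\item[(a)] $\Phi$ and $\Psi$ turn projectively flat unitary bundles into regular ones of the same curvature. For $E\in\Der^b(X)$ and $V\in\Der^b(A)$ we have $\chi(V\otimes\Phi E)=\int_A\ch(V)\ch(E)$, where $\ch(E)$ is regarded as a constant form.
\item[(b)] For $B$ on $X\times T$ and $B'$ on $A\times T$, the direct images of $\Phi B\otimes B'$ and $B\otimes\Psi B'$ on $T$ are naturally isomorphic up to a fixed positive multiple.
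\item[(c)] $\Psi\Phi$ is isomorphic to a generic $g\in X\times\hat X$, and similarly for $\Phi\Psi$.
\item[(d)] For generic $g$ defined on $\Omega$ we have $\Phi gB\cong\Phi B$, naturally in complexes $B$ over $M\otimes L^\infty(\Omega)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The first claim follows from the definition. The Chern form of $\Phi E$ is the average of the translates of the Chern form of $E$. So the second claim is the index theorem for von Neumann coefficients \cite{Sch}.

(b) Let $\CC^n$ act diagonally on $X\times A$. For a transversal $\Sigma$, the $L^2$-sections of $B\boxtimes B'$ over $\CC^n\times\Sigma$ form a module over the von Neumann algebra of the groupoid restricted to $\Sigma$. The superconnection acts along $\CC^n$ and $T$. For $\Sigma=X\times0$ and $\Sigma=0\times A$ the algebras are $M_1$ and $M_2$, and the smooth bounded vectors are the two direct images. Both are full corners of the module for the disjoint union of these transversals.

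(c) Choose a measurable lift $\tilde y\in\CC^n$ of $y\in A$. The fibre of $\Psi\Phi B$ at $z$ is induced from $B_{z+x'}$ with $x'=x+\tilde y\in X$. An element $\lambda\in\Lambda$ acts by the product $w_\lambda$ of its unitary in $M_2$ and the unitary of $M_1$ which corrects the lift. The $w_\lambda$ form a representation of $\Lambda$ and commute with all functions $f(x')$. Moreover $\tr(f(x')w_\lambda)=0$ for $\lambda\ne0$. So together they generate $L^\infty(X\times\hat X)$ with the Haar measure.

(d) The translation by $g$ is absorbed by translating $x\in X$, and the twist by multiplying the unitaries of $M_1$ by a character. This is an automorphism of $M_1\otimes L^\infty(\Omega)$ which fixes $L^\infty(\Omega)$.
\end{proof}

\begin{prop}\label{covers}
With respect to $\Phi$, every object $Q$ of $\Perf(X;\bM)$ has a $(\phi,\eps)$-cover, for all $\phi$ and all $0<\eps<1/8$.
\end{prop}
\begin{proof}
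Put $\eps'=\eps/3$. Apply Corollary \ref{resol} to $\cO_\Delta$ on $X\times X$. Tensor with $d^*\LL_k$, which is trivial near $\Delta$. Then take the direct image under $[m]\times[m]$ and project to the summand $\cO_\Delta$. We obtain a morphism of kernels $\cK\to\cO_\Delta$, where $\cK$ is regular of curvature $\gamma(k/m^2,a_0/m^2)$. Its cone is a summand of an extension of flat twists of $\cO_\Delta[1]$ and of shifts $[j]$, $j\ge1$, of regular bundles of curvature $\gamma(k/m^2,a_j/m^2)$.

Put $\Theta=\Phi\cK\Psi$ and $\Theta_0=\Phi\Psi$. By Lemma \ref{phi}(a) and (b), the kernel of $\Theta$ is regular with the same curvature as $\cK$. Up to a multiple it is a generic twist of the bundle in Corollary \ref{gauss}. The same applies to the terms of the cone. Choose $m$ and then $k$ large. By Lemma \ref{twist}, $\Theta_0$ preserves phases, $\Theta$ moves them by less than $\eps'$, and
\begin{equation}\label{conephase}
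\cone(\Theta S\to\Theta_0S)\in\cP(>\phi+1/2)\qquad\text{for }S\in\cP(>\phi).
\end{equation}

Let $G=\Phi Q$, let $g$ be generic, and consider $Q'=g^{-1}\cK gQ\to Q$. By Lemma \ref{phi}(c) and (d), the morphism $\Phi Q'\to\Phi Q$ is isomorphic to $\Theta G\to\Theta_0G$. The kernels of $g^{-1}\cK g$ and $\cK g$ are regular of the same rank and curvature. Hence there is also an isomorphism $Q'\cong\cK\Psi G$.

Lift $S'\oplus S'[1]\to G$, where $S'=G_{>\phi-2\eps'}$, to a morphism $K\to G$ of complexes on $A$. We claim that
\[ T=\cK\Psi K\longrightarrow\cK\Psi G\cong Q'\longrightarrow Q \]
is a cover. Certainly $\Phi T=\Theta K\in\cP(>\phi-\eps)$. The cone of $\Theta S'\to\Theta G$ lies in $\cP(\le\phi-\eps')$. So every morphism from $\cP(>\phi-\eps')$ to $\Phi Q'$ lifts to $\Phi T$. In particular, for $S=G_{>\phi}$ the composition
\[ \Theta S\to\Theta_0S\to\Phi Q\to\Phi\cone(T\to Q) \]
vanishes. The map $(\Phi Q)_{>\phi}\to\Phi Q$ factors through $\Theta_0S$. Now the claim follows from \eqref{conephase}.
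\end{proof}

Fix $E\in\Der^b(X)$. Call $\phi$ \emph{ordinary} for $E$ if $\|(\Phi E)_{(\phi,\phi+\eps]}\|\to0$ for $\eps\to0$. Since monotone functions have countably many jumps, all but countably many $\phi$ are ordinary. Fix such a $\phi$ and put $S=(\Phi E)_{>\phi}$.

Let $\cI$ be the category of morphisms $T\to E$ in $\Perf(X;\bM)$ with $\Phi T\in\cP(>\phi)$. It has finite homotopy colimits, so it is filtered. For a complex $W$ on $X$ over a factor $M_W$, let $\bS^i(W)$ be the completed colimit of $H^i(X,W\otimes T)$ over $\cI$. It is a module over $\cU(M_W\otimes\bM)$. The unitary group of $\bM$ acts on it semilinearly through conjugation.

\begin{theorem}\label{tower}
There is a sequence $T_1\to T_2\to\dots$ in $\cI$ such that $\bS^i(W)$ is the completed colimit of $H^i(X,W\otimes T_j)$ for all $W$ and $i$. The module $\bS^i(W)$ has finite dimension. Up to a fixed multiple, $\bS^i(\Psi V)\cong H^i(A,V\otimes S)$ naturally in $V\in\Der^b(A)$.
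\end{theorem}
\begin{proof}
Call $T\in\cI$ \emph{$\delta$-good} if the part of $\cone(\Phi T\to S)$ of phase $\le\phi+1/\delta$ has size $\le\delta$. Every $T\in\cI$ maps to a $\delta$-good object. To see this, apply Lemma \ref{cover} to $\cone(T\to E)$, with $\phi+\eps$ in place of $\phi$. The remaining phases in $(\phi,\phi+\eps]$ contribute little, by \eqref{quot} and because $\phi$ is ordinary.

By Corollary \ref{resol}, $W$ is a summand of a finite extension of shifts of bundles $\LL_{-a}\cong\Psi L^{-a}$. Use Lemma \ref{phi}(b) for these. For fixed $W,i$ and small $\delta$, a morphism between $\delta$-good objects then induces a map on $H^i(X,W\otimes-)$ whose kernel and cokernel have dimension $O(\delta)$. The same follows for the map from a $\delta$-good object to the colimit. So any sequence of $2^{-j}$-good objects will do.
\end{proof}

\section{The descent to coherent sheaves}

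In this section we show that $S$ comes from $\Der^b(X)$. The first part removes $\bM$ from the modules $\bS^i(W)$. In the second part we construct coherent sheaves from the resulting Hilbert modules.

The operators comparing different models of $\bS^i(W)$ are unbounded and need not be integrable, so we cannot average them. We use a kind of median instead. For bounded operators it is a fixed point mean as in \cite{HL}. A \emph{metric} on a finitely generated projective $\cU(M)$-module is a positive definite $\cU(M)$-valued Hermitian form. It determines a Hilbert $M$-module. Let $x:h=x(x+h)^{-1}h$ be the parallel sum, and let $\EE$ be the conditional expectation from $M\otimes N$ to $M$.

\begin{lemma}\label{median}
Let $H$ be a finitely generated projective $\cU(M)$-module, and let $h$ be a metric on its extension to $\cU(M\otimes N)$. There is a unique metric $m=m(h)$ on $H$ with $m=2\EE(m:h)$. If $\alpha:H\to H'$ is $\cU(M)$-linear and $\alpha^*h'\alpha\le h$, then $\alpha^*m(h')\alpha\le m(h)$.
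\end{lemma}
\begin{proof}
After choosing a reference metric we regard metrics as positive injective affiliated operators. Put $f(t)=t/(1+t)$ and
\[ q_w=w^{-1/2}(w:h)w^{-1/2}=f(w^{-1/2}hw^{-1/2}). \]
The equation reads $\EE q_m=1/2$.

We first show that $0\le x\le2\EE(x:h)$ implies $x\le m$ for any solution $m$. We may assume $m=1$. Let $e$ be the spectral projection of $x$ for $(1,\infty)$, put $w=\max(x,1)$, and suppose $e\ne0$. Since $x\le2\EE(w:h)$, we have $\tr(eq_w)\ge\tr(e)/2=\tr(eq_1)$. Since $w:h\ge1:h$, we have $\tr((1-e)q_w)\ge\tr((1-e)q_1)$. But $\tr q_w=\tr f(h^{1/2}w^{-1}h^{1/2})<\tr f(h)=\tr q_1$, a contradiction. This proves uniqueness. It also proves the last assertion, because $\alpha^*(x:h')\alpha\le\alpha^*x\alpha:h$.

If $h$ and $h^{-1}$ are bounded, the iteration $x\mapsto2\EE(x:h)$ starting at $\|h\|$ decreases to a solution. For such a solution let $e$ be the spectral projection of $m$ for $(t,\infty)$. Jensen's inequality gives
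\[ \tr(e)/2=\tr(eq_m)\le\tr f(h/t). \]
As $m(h^{-1})=m(h)^{-1}$, there is a similar bound for $m^{-1}$. For general $h$, clip the spectrum of $h$ to $[1/l,k]$. The corresponding solutions are monotone in $k$ and in $l$, and they and their inverses are bounded in measure. Letting $k\to\infty$ and then $l\to\infty$, they converge in measure to a solution.
\end{proof}

By a \emph{morphism} $\alpha:\LL_a\to\LL_b$ we now mean a holomorphic bundle map over any algebra $R$ with embeddings of $\cN_a$ and $\cN_b$. We write $\|\alpha\|$ for its supremum norm.

\begin{prop}\label{descent}
Let $W$ be an object of $\Der^b(X)$ or one of the $\LL_a$, $a\ge1$. Then $\bS^i(W)$ is obtained by extension of scalars from a Hilbert $M_W$-module $S^i(W)$ of finite dimension, whose vectors are fixed by the unitary group of $\bM$. These modules can be chosen so that every $\alpha:\LL_a\to\LL_b$ induces an operator of norm $\le\|\alpha\|$.
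\end{prop}
\begin{proof}
The sequence $T_j$ is defined over a separable $\mathrm{II}_1$ factor $N$. Let $H$ be the completed colimit of its cohomology over $\cU(M_W\otimes N)$. Let $t_j$ be the map to $H$ from the reduced $L^2$-cohomology of $W\otimes T_j$. For sufficiently small $\eps_j>0$, the same for all $\LL_a$, the formula $h^{-1}=\sum\eps_jt_jt_j^*$ defines a metric on $H$. A morphism $\alpha$ has norm $\le\|\alpha\|$ on $L^2$-cohomology, hence also for these metrics.

By Theorem \ref{tower}, every embedding of $N$ into $\bM$ identifies $\bS^i(W)$ with an extension of $H$. Take three embeddings whose images generate the tensor product $N_1\otimes N_2\otimes N_3$. The transition between the first two identifications is fixed by all unitaries commuting with $N_1\otimes N_2$. So it is defined over $\cU(M_W\otimes N_1\otimes N_2)$, and similarly for the other pairs.

Take the metric $h$ of the third copy and apply Lemma \ref{median}, with the expectation over $N_3$. By uniqueness the median is compatible with extension of scalars. So the result is defined over both the first and the second copy. It does not depend on the choice of the third embedding, because two choices are conjugate by a unitary commuting with $N_1$. In this way we get a metric on $\bS^i(W)$ which is defined over all three copies. The norm bound for $\alpha$ survives.

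Let $H_1,H_2,H_3$ be the three Hilbert modules, and put $S^i(W)=H_1\cap H_2$. For the same reason as before, this is also $H_1\cap H_3$. Expand a vector of $H_3$ in an orthonormal basis of $L^2(N_3)$. Its coefficients lie in $H_1$ and in $H_2$. Hence $H_3=S^i(W)\otimes L^2(N_3)$. Finally, any given unitary of $\bM$ commutes with a suitable choice of $N_2$, and so it fixes $S^i(W)$.
\end{proof}

A \emph{system} is a sequence $(N_a)_{a\ge a_0}$ of Hilbert $\cN_a$-modules of finite dimension, together with $R$-linear operators $N(\alpha)$ of norm $\le\|\alpha\|$ for all morphisms $\alpha:\LL_a\to\LL_b$. We require $N(\alpha)$ to be linear and functorial in $\alpha$ and compatible with extension of scalars. Left multiplication by an element of $R$ commuting with $\cN_a$ must act as itself. By Proposition \ref{descent}, the modules $S^i(\LL_a)$ form a system.

We write $U_\lambda v=vu_\lambda^{-1}$ for $v\in N_a$. Let $\fF_k$ be the Fock space of holomorphic $L^2$-sections of $L^k$ on $\CC^n$.

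\begin{lemma}\label{fock}
A system has bounded, associative, $\Lambda$-equivariant multiplications $\fF_k\otimes N_a\to N_{a+k}$, $k\ge1$, defined on the Hilbert tensor product. Let $\varphi:N\to N'$ be a sequence of bounded module maps between systems which commutes with these multiplications. Then $\varphi$ commutes with every $\alpha:\LL_b\to\LL_c$, provided that $\fF_{b-a}\cdot N_a$ is dense in $N_b$ for some $a<\min(b,c)$.
\end{lemma}
\begin{proof}
Let $s\in\fF_k$ be integrable and $b=a+k$. Then
\[ \alpha_s=\sum_{\lambda\in\Lambda}U_\lambda s\otimes u_\lambda^{-1}\otimes u_\lambda \]
is a morphism $\LL_a\to\LL_b$ over $\cN_a\otimes\cN_b$, with $\|\alpha_s\|\le c\|s\|_{L^1}$. By $\cN_a$-linearity there is an operator $v\mapsto s\cdot v$ such that
\[ N(\alpha_s)(v\otimes1)=\sum_\lambda u_\lambda\otimes s\cdot U_\lambda v. \]
Equivariance follows from $\alpha_{U_\lambda s}=(u_\lambda\otimes1)\alpha_s(1\otimes u_\lambda^{-1})$. The composition $\alpha_{s'}\alpha_s$ is the norm convergent sum over $\lambda$ of the morphisms $\alpha_{s'U_\lambda s}$, multiplied on the left by $u_\lambda^{-1}\otimes u_\lambda\otimes1$ and by scalars of modulus one. Comparing constant coefficients gives $s'\cdot(s\cdot v)=(s's)\cdot v$.

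Applying $N(\alpha_s)$ to $\sum U_\lambda^{-1}v_\lambda\otimes u_\lambda^{-1}$ gives
\[ \Big\|\sum_\lambda(U_\lambda s)\cdot v_\lambda\Big\|^2\le\|\alpha_s\|^2\sum_\lambda\|v_\lambda\|^2. \]
Use this for the normalized reproducing kernels at the points of a fundamental domain, and integrate. The reproducing formula then shows that the multiplication is bounded on $\fF_k\otimes N_a$.

The map $\varphi$ commutes with all $\alpha_s$, because $N(\alpha_s)$ is determined by the multiplication. Let $\alpha:\LL_b\to\LL_c$ be defined over $R$. The composition $\alpha\alpha_s$ takes values in the $C^*$-algebra generated by $R$ and the $u_\lambda\in\cN_a$. A partition of unity approximates it uniformly by finite sums of terms $(u_\lambda\otimes1)\alpha_t(1\otimes r)$, with $t$ smooth and compactly supported. The Bergman projection is bounded in the supremum norm, so we can make the $t$ holomorphic and integrable. Hence $\varphi$ commutes with $\alpha\alpha_s$. The density assumption gives the claim.
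\end{proof}

For a coherent sheaf $F$ on $X$ put $\Gamma_c(F)=H^0(X,F\otimes\LL_c)$. By Lemma \ref{vanish}, for $c\gg0$ it preserves a given short exact sequence, and it is nonzero if $F\ne0$.

\begin{prop}\label{serre}
\begin{enumerate}
\item[(a)] Let $N$ be a system, and let $N^{(a)}$ be the part generated by the degrees $\le a$. There are coherent sheaves $F_a\subset F_{a+1}\subset\dots$ such that, for $c\gg0$ depending on $a$, we have $\Gamma_c(F_a)\cong N^{(a)}_c$ over $\cU(\cN_c)$. These isomorphisms are compatible with the inclusions and with all morphisms $\alpha$.
\item[(b)] Let $F,F'$ be sheaves obtained in this way. A family of $\cU(\cN_c)$-linear maps $\Gamma_c(F)\to\Gamma_c(F')$, $c\gg0$, which commutes with all $\alpha$ is induced by a morphism $F\to F'$.
\end{enumerate}
\end{prop}
\begin{proof}
(a) Consider the holomorphic Hilbert bundle $P=\bigoplus_{j\le a}(L^{-j}\otimes N_j)/\Lambda$ on $X$. For $b>a$, the holomorphic $L^2$-sections of $P\otimes L^b$ on $\CC^n$ form the space $\Pi_b=\bigoplus_j\fF_{b-j}\otimes N_j$. Let $R_b$ be the kernel of $\Pi_b\to N_b$. Evaluation gives a bundle map $(L^{-b}\otimes R_b)/\Lambda\to P$.

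The module $R_b^\perp$ has finite dimension. So it has a Parseval frame $U_\lambda\xi_l$ with $\sum_l\|\xi_l\|^2<\infty$. Since $\sum_\lambda\|\xi(z+\lambda)\|^2\le c\|\xi\|^2$, evaluation at $z$ is Hilbert--Schmidt on $R_b^\perp$. It is surjective on $\Pi_b$. Hence on $R_b$ it has closed range of finite codimension. Locally our bundle map is therefore the sum of an isomorphism and a map to a bundle of finite rank, and its cokernel is coherent.

The quotients of $P$ by the images for $b\le b_0$ stabilize as $b_0$ grows, because $X$ is compact. We obtain a presentation $P'\to P\to F_a\to0$ by Hilbert bundles, with $F_a$ coherent, such that every $R_b$ maps to zero in $F_a$. Represent $F_a$ by a superconnection and apply Lemma \ref{vanish} to the total complex of this presentation. For $c\gg0$ it shows that the $L^2$-sections of $F_a\otimes L^c$ are the quotient of $\Pi_c$ by the image of $\bigoplus_{b\le b_0}\fF_{c-b}\otimes R_b$. This image lies in $R_c$, and $R_c$ maps to zero. So the quotient is $\Pi_c/R_c$. It injects into $N_c$, and Lemma \ref{fock} gives the compatibility with all $\alpha$. The natural map $F_a\to F_{a+1}$ is injective on $\Gamma_c$ for $c\gg0$, hence injective.

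(b) The graph is a subsystem of the Hilbert system of $F\oplus F'$. The sheaves which (a) attaches to it inject into $F\oplus F'$ by evaluation, so they stabilize. The limit projects isomorphically to $F$, since it does so on $\Gamma_c$ for $c\gg0$.
\end{proof}

\begin{prop}\label{finite}
There are coherent sheaves $F^i$ on $X$, almost all zero, such that $S^i(\LL_c)\cong\Gamma_c(F^i)$ over $\cU(\cN_c)$ for $c\gg0$, compatibly with all $\alpha$.
\end{prop}
\begin{proof}
We work with quasi-coherent sheaves of $\cU(\bM)$-modules on $A$, modulo those whose sections over affine open sets are null. If $F$ is a coherent sheaf on $X$, then $\Phi F$ is a sheaf, by Lemmas \ref{vanish} and \ref{phi}(b). The cohomology sheaf $\cH^i(S)$ is associated with the graded module $\bigoplus_cH^i(A,L^c\otimes S)$. So Theorem \ref{tower} and Proposition \ref{serre} give $\cH^i(S)=\bigcup_a\Phi F^i_a$. It suffices to show that these finitely many chains stabilize. The assertion then follows from the hypercohomology spectral sequence and Lemma \ref{vanish}.

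Let $F$ be one of the countably many sheaves $F^i_a$ and $F^i_b/F^i_a$. For distinct points $y\in C$, the subsheaves of $\Phi F$ killed by the equations of the fibres $z_1=y$ form a direct sum. The global sections of each twist of $\Phi F$ have finite dimension. So all but countably many of these subsheaves are null. Repeating this argument, we see that the derived restriction of $\Phi F$ to a very general translate $D$ of a coordinate subtorus is again a sheaf. Its high twists have no higher cohomology.

If $\operatorname{codim}F>\dim D$, the Hilbert polynomial of $\Phi F|_D$ is zero by Lemma \ref{phi}(a), and so $\Phi F|_D=0$. If $\operatorname{codim}F\ge k=\dim D$, it follows that $\Phi F|_D$ is unchanged by twisting with general coordinate divisors. So it has no higher cohomology, and
\[ \dim H^0(D,\Phi F|_D)=\int_D\ch_k(F). \]

Suppose inductively that there is an $a$ such that all $F^i_b/F^i_a$ have codimension $\ge k$. Let $\dim D=k$. For $p>0$ the module $H^p(D,\cH^i(S)|_D)$ is a quotient of $H^p(D,\Phi F^i_a|_D)$, so it has finite dimension. The cohomology of $S|_D$ has finite dimension too. By the spectral sequence, so does $H^0(D,\cH^i(S)|_D)$. Therefore $\int_D\ch_k(F^i_b/F^i_a)$ is bounded in $b$. Summing over all coordinate subtori, the $\eta$-degree of the codimension $k$ cycle of $F^i_b/F^i_a$ is bounded. The degrees of subvarieties of $X$ are bounded below by a positive constant. So after increasing $a$ all quotients have codimension $\ge k+1$. For $k=n$ this finishes the proof.
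\end{proof}

\begin{theorem}\label{honest}
Let $E\in\Der^b(X)$ and let $\phi$ be ordinary for $E$. There is a morphism $E'\to E$ in $\Der^b(X)$ whose image under $\Phi$ is $(\Phi E)_{>\phi}\to\Phi E$.
\end{theorem}
\begin{proof}
Write $\cU=\cU(\bM)$. By Proposition \ref{descent}, $V(E')=S^0(E'^\vee)$ is the space of invariant vectors in $\bS^0(E'^\vee)=V(E')\otimes\cU$. So $V$ is a contravariant cohomological functor from $\Der^b(X)$ to finite-dimensional vector spaces.

The image of the uncompleted colimit in $V(E')\otimes\cU$ is an invariant submodule of full dimension. It is everything, because finitely many conjugates of any nonzero projection generate $\cU$ as a right ideal. Hence every $v\in V(E')$ has the form $fm^{-1}$, where $f:E'\to T$ is a morphism over $\bM$ with $T\in\cI$, and $m\in\bM$ is invertible in $\cU$. It induces maps
\[ v_*:H^i(X,W\otimes E')\otimes\cU(M_W\otimes\bM)\to\bS^i(W). \]
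They depend only on $v$, and so they preserve invariant vectors.

We construct by induction on $r$ an object $E'\in\Der^{<r}(X)$ and $v\in V(E')$ such that $v_*$ is an isomorphism for $i<r$ and $W=\LL_c$, $c\gg0$. For $r\ll0$ take $E'=0$. For the induction step put $F=F^r[-r]$, and let $K$ be the kernel of $\Hom(F[-1],E')\to V(F[-1])$. Put
\[ E''=\cone\big(K\otimes F[-1]\to E'\big)\oplus\big(V(F)\otimes F\big). \]
Then $v$ extends to some $v''\in V(E'')$ which is tautological on the second summand. The cone of $E'\to E''$ is $F^{\oplus l}$ for some $l$.

Represent $v''$ as above. Let $\mathbf{Z}^i(W)$ be defined like $\bS^i(W)$, but with the cones of the restricted maps $E'\to T$ in place of $T$. We get natural maps from $H^i(X,W\otimes F^{\oplus l})$ to $\mathbf{Z}^i(W)$. By the long exact sequence and the choice of $E''$, the map
\begin{equation}\label{onto}
\Hom(F,F^{\oplus l})\otimes\cU\longrightarrow\mathbf{Z}^0(F^\vee)
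\end{equation}
is surjective.

For $c\gg0$ we have $\mathbf{Z}^i(\LL_c)=0$ if $i<r$, and $\mathbf{Z}^r(\LL_c)=\bS^r(\LL_c)$. In degree $r$ the natural map is $v''_*$. By Propositions \ref{finite} and \ref{serre}(b) it is induced by a morphism of sheaves $\rho:(F^r)^{\oplus l}\to F^r$. Resolve $F^r$ as in Corollary \ref{resol}, with all $a_j$ large and with first terms $W_1\to W_0$. After extension of scalars we find
\[ \mathbf{Z}^0(F^\vee)=\ker\big(\mathbf{Z}^r(W_0^\vee)\to\mathbf{Z}^r(W_1^\vee)\big), \]
and this kernel is the extension of $\Hom(F^r,F^r)$. Under this identification \eqref{onto} is composition with $\rho$. So $\rho$ has a section $F^r\to(F^r)^{\oplus l}$. The pull-back of $E''\to F^{\oplus l}$ along this section, with the restriction of $v''$, completes the induction step.

For $r\gg0$ the resulting map $\Phi E'\to S$ is an isomorphism on the cohomology of all high twists, so it is an isomorphism. The image of $v$ in $\Hom(E',E)\otimes\cU$ is invariant, and so it is a morphism $E'\to E$ in $\Der^b(X)$.
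\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\cP_X(I)=\{E\in\Der^b(X)\mid\Phi E\in\cP(I)\}$. Let $f:E_1\to E_2$ with $E_1\in\cP_X(>\phi)$ and $E_2\in\cP_X(\le\phi)$. Then $\phi$ is ordinary for $E_2$, and in the category $\cI$ of $E_2$ the zero object is $\delta$-good for all $\delta$. So all $\bS^i(W)$ vanish. But $f$ is an object of $\cI$, so it lies in the image of $\bS^0(E_1^\vee)\to\Hom(E_1,E_2)\otimes\cU(\bM)$. Hence $f=0$. In particular, $\Phi E=0$ implies $E=0$.

By Lemma \ref{phi}(a), the charge of $\Phi E$ is a fixed positive multiple of $(-1)^{n-1}Z_{B,\omega}(E)$. Since $C$ has complex multiplication, the Chern characters of line bundles span $\bigoplus_pH^{p,p}(A,\RR)$. So the same lemma gives $\|\ch(E)\|\le c\|\Phi E\|$. For $0\ne E\in\cP_X((a,b])$ with $b-a\le1/2$ we obtain
\[ \|\ch(E)\|\le c\|\Phi E\|\le c'|Z_{B,\omega}(E)|,\qquad Z_{B,\omega}(E)\ne0. \]
As $\ch(E)$ lies in a lattice, $|Z_{B,\omega}(E)|$ is bounded below by a positive constant on such objects.

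By Theorem \ref{honest} any $E$ can be truncated inside $\Der^b(X)$ at all but countably many phases. Cut it into pieces belonging to intervals of length $\le1/2$. By the lower bound, the number of nonzero pieces stays bounded under refinement. Take a subdivision with the maximal number. Then no piece can be cut further, so each lies in some $\cP_X([\phi,\phi])$. This is a Harder--Narasimhan filtration. Lowering all phases by $n-1$ gives a stability condition with central charge $Z_{B,\omega}$, and the displayed inequality is the support property.
\end{proof}

\end{document}
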